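# A dimension-independent bound for the second Betti number of hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact hyperkähler manifold of complex dimension at least 50 has $b_2\le 23$. This is sharp in every such dimension. Consequently $b_2$ is bounded by an absolute constant. The proof uses the lines in the base of a Lagrangian fibration to construct a surface of geometric genus one that carries the transcendental cohomology of the manifold.

## 1. Introduction

A *hyperkähler manifold* is a simply connected compact Kähler manifold $X$, of dimension $2n$, such that $H^0(\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Its real Looijenga–Lunts–Verbitsky (LLV) algebra is $\mathfrak{so}(4,b_2-2)$. Bounding $b_2$ is one of the main intended applications of this algebra; see Tighe [Ti, §6.1]. The known examples with $n\ge2$ have $b_2=23$ (type $K3^{[n]}$), $7$ (Kummer type), $8$ (OG6) and $24$ (OG10).

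The best previous results are the following.

* Guan [Gu] proved $b_2\le23$ for $n=2$, and Fu–Wang–Wang–Zheng [FWWZ] proved it for $n=3$.
* Kim–Laza [KL] deduced a bound growing with $n$ from a conjecture of Green–Kim–Laza–Robles [GKLR] on LLV weights.
* Fu–Wang–Zheng [FWZ] proved $b_2\le46$ for $n=4$ and $b_2\le 8n+13$ for $n\ge5$.

We remove the dependence on $n$, and obtain the optimal bound in all but finitely many dimensions.

**Theorem.** *A hyperkähler manifold of dimension $2n\ge50$ has $b_2\le23$.*

Equality holds for $K3^{[n]}$. Combining the Theorem with the bounds above for $n\le24$ gives:

**Corollary.** *Every hyperkähler manifold has $b_2\le205$. In particular, only finitely many real LLV algebras occur in all dimensions together.*

We do not determine the optimal bound for $4\le n\le24$.

Besides established results, the proof of the Theorem uses two statements from 2026 preprints.

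**(I)** If $b_2\ge5$, then $X$ deforms to a projective hyperkähler manifold with a Lagrangian fibration $f$ over $\mathbb P^n$. This follows from the SYZ theorem [EM, OA1] and the theorem on the base [OA2]; see [FWZ, Prop. 2.1].

**(II)** If moreover $n\ge5$ and the Picard number is two, then $\dim IH^1(\ell,R^1f_*\mathbb Q)\le8n+11$ for a general line $\ell\subset\mathbb P^n$ [FWZ, (1.1) and §3].

**Outline.** The idea of restricting $f$ to a line comes from [FWZ]. We let the line move. The variable part of $IH^1(\ell,R^1f_*\mathbb Q)$ then has a finite monodromy group $G$, and it consists of Mordell–Weil classes (§3). Evaluating these sections at a point $x$, over all lines through $x$, produces subvarieties of the fibre over $x$ (§4). The structure of $G$ forces one of them to be a curve (§5). These curves are hyperplane sections of a surface (§6). The transcendental cohomology of $X$ then comes from a surface with $p_g=1$ (§§6–7), and Noether's formula gives the number 23.

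**Conventions.** A *variation* is a polarizable rational variation of Hodge structure of type $(1,0)+(0,1)$, with an invariant lattice, on a Zariski open set. Its intersection complex underlies a Hodge module $M$. We write $F_0M$ for the lowest Hodge piece of the left $\mathcal D$-module; it extends the Hodge bundle. The *drop* of an operator $g$ is $\operatorname{rk}(g-1)$. A form on a variety is *holomorphic* if it is holomorphic on a smooth projective model. Tangent bundles are denoted $\mathcal T$.

## 2. The variation of Hodge structure

**From now on we assume $n\ge25$ and $b_2\ge24$, and seek a contradiction.**

By (I) and [Ma2], we may assume that $X$ is projective with a Lagrangian fibration $f:X\to B=\mathbb P^n$, and is very general among the deformations preserving $f$ and an ample class. Then $X$ has Picard number two. Its transcendental Hodge structure $T\subset H^2(X,\mathbb Q)$ is irreducible, has Hodge group $SO(T)$, and satisfies
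$$h^{2,0}(T)=1,\qquad \dim T\ge22 .$$

**Lemma 2.1.** *The Hodge structure $T$ does not embed in*

1. *$H^2(S)$, for a smooth projective surface $S$ with $p_g=1$;*
2. *$IH^1(C,W)$, for a rank two variation $W$ on a curve with $h^{2,0}(IH^1(C,W))=1$.*

*Proof.* In (1) we may take $S$ minimal. Noether's formula gives $b_2(S)=22-8q(S)-K_S^2\le22$, and $H^2(S)$ contains an ample class. In (2), the elliptic surface attached to $W$ has $p_g=1$, and its $H^2$ contains $IH^1(C,W)$. ∎

Call a variation $V$ on $\mathbb P^m$ *special* if $F_0M\cong\mathcal T_{\mathbb P^m}$ and $T$ embeds in $IH^1(\mathbb P^m,V)$. The space $F^2IH^1$ consists of the closed sections of $\Omega^1\otimes F_0M$. Since $\mathcal T_{\mathbb P^m}$ is simple, for special $V$ this space is spanned by an isomorphism
$$\theta:\mathcal T_{\mathbb P^m}\to F_0M,\qquad\nabla\theta=0 .$$
For a general line $\ell$, weak Lefschetz and Zucker's theorem [Zu] give
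$$T\subset IH^1(\ell,V),\qquad h^{2,0}(IH^1(\ell,V))=h^0(\omega_\ell\otimes\mathcal T_{\mathbb P^m}|_\ell)=1. \tag{2.1}$$

The variation $R^1f_*\mathbb Q$ is special. Indeed, by [Ko, Sa2], hard Lefschetz and Matsushita's theorem [Ma1],
$$\omega_B\otimes F_0M\cong R^{n-1}f_*\omega_X\cong\Omega_B^{n-1}.$$
Moreover, $\sigma$ vanishes on the fibres, and its class does not come from an open subset of the rational variety $B$. The decomposition theorem therefore gives a nonzero, hence injective, map $T\to IH^1(B,R^1f_*\mathbb Q)$. Here $\theta$ is contraction with $\sigma$.

For Lagrangian fibrations the next lemma is essentially known (cf. [HO]). We need it for all special variations.

**Lemma 2.2.** *Let $\gamma\ne1$ be the monodromy of a special variation around a divisor. Either $\gamma$ is unipotent of drop one, or it has drop two and no eigenvalue $1$ on $\operatorname{im}(\gamma-1)$. In both cases $\operatorname{gr}^W_1$ of the invariant part of the limit mixed Hodge structure has dimension $2m-2$.*

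*Proof.* Near a general point, let the divisor be $z_1=0$ and put $\theta_j=\theta(\partial_j)$. Here $F_0M$ is a subbundle of the Deligne extension with residues in $(-1,0]$. For $j\ge2$ we have
$$\nabla_1\theta_j=\nabla_j\theta_1, \tag{2.2}$$
so the residue kills $\theta_j$ along the divisor. Thus $\dim F^1(\ker(\gamma-1))\ge m-1$.

Let $V_1$ be the generalized $1$-eigenspace, and let $\nu$ be the drop of $\gamma$ on $V_1$. The space $\ker(\gamma-1)$ has weights $0$ and $1$, and its weight zero part has dimension $\nu$. Hence
$$\dim V_1-\nu\ge2m-2+\nu .$$
Since $\dim V_1$ is even and at most $2m$, the assertions follow. ∎

**Lemma 2.3.** *A special variation has nontrivial monodromy around some irreducible hypersurface that is not a hyperplane.*

*Proof.* Take a counterexample with $m$ minimal. By (2.1) and Lemma 2.1, $m\ge2$. The variation is not constant, so it has nontrivial monodromy around a hyperplane $i:H\hookrightarrow\mathbb P^m$, locally $z_1=0$.

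We have $i^*M=K[1]$, where $K=\ker(\mathrm{can}:\psi_1M\to\phi_1M)$ has weights at most $m$. Let $M'$ be the summand of $\operatorname{gr}^W_mK$ with strict support $H$. By Lemma 2.2 it extends a variation $V'$ of rank $2m-2$. This variation is again smooth outside a hyperplane arrangement. We show that it is special, contradicting minimality.

Let $\mathsf V^\bullet$ be the Kashiwara–Malgrange filtration along $H$. By [Sa1, §3.2],
$$F_0M\subset\mathsf V^{>-1}M,\qquad F_0M\cap\mathsf V^{>0}M=z_1F_0M .$$
So $F_0K$ is a subsheaf of rank $m-1$ of $\mathcal T_{\mathbb P^m}|_H$.

By (2.2), $\partial_1\theta_j\in\mathsf V^{>-1}M$ for $j\ge2$. Since $\partial_1$ is injective on $\operatorname{gr}_{\mathsf V}^\alpha$ for $\alpha\neq0$, the section $\theta_j$ lies in $\mathsf V^0M$, and $\mathrm{can}$ kills its class. Thus $F_0K$ contains the subbundle $\mathcal T_H$, and therefore equals it. The surjection $F_0K\to F_0M'$ is an isomorphism because the ranks agree.

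Finally, the morphism of Hodge structures $IH^1(\mathbb P^m,V)\to IH^1(H,V')$ sends $\theta$ to $\theta|_{\mathcal T_H}\ne0$. It is therefore injective on $T$. ∎

From now on $V=R^1f_*\mathbb Q$. Let $\Delta\subset B$ be the union of the divisors around which $V$ has nontrivial monodromy. Let $\mathcal A\to B\setminus\Delta$ be the associated abelian scheme, with fibres $A_x$. For results related to the next lemma, see [Va].

**Lemma 2.4.** *The monodromy of $V$ is Zariski dense in $Sp_{2n}$, and the period map is generically immersive. In particular, a very general $A_x$ has Hodge group $Sp_{2n}$ and is simple.*

*Proof. Irreducibility.* Decompose $V_{\mathbb C}$ into irreducible complex variations. As $\mathcal T_B$ is indecomposable, exactly one summand has a $(1,0)$-part. By conjugation, exactly one has a $(0,1)$-part.

Suppose these differ. Then the Hodge decomposition is flat and the monodromy is finite. Its commutant has dimension at most four and contains the Hodge group of $V_x$. The Hodge group of $T\oplus V_x$ is then the product of the two Hodge groups, so every nonzero quotient of $T\otimes V_x^\vee$ has level three. But (2.1) embeds $T$ in $H^1(\ell')\otimes V_x$ for a finite cover $\ell'\to\ell$, a contradiction.

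So $V_{\mathbb C}$ is irreducible and $f$ is not isotrivial. A non-isotrivial Lagrangian fibration has generically immersive period map, by Bakker's theorem [Ba].

*Isotypic components.* Let $\mathbf H$ be the Zariski closure of the monodromy group. Its identity component $\mathbf H^\circ$ is semisimple and nontrivial. The monodromy group is generated by local monodromies $\gamma$, all of drop at most two.

Suppose $V_{\mathbb C}$ has several $\mathbf H^\circ$-isotypic components $V_i$. Some $\gamma$ moves one of them, so they all have dimension two. If $\gamma V_i=V_j\ne V_i$, then $V_i\oplus V_j$ is rational, being the $\mathbf H^\circ$-span of $\operatorname{im}(\gamma-1)$. Intersecting two such sums shows that one $V_i$, and hence each, is rational. So $V|_\ell$ is the direct image of a rank two variation. This contradicts (2.1) and Lemma 2.1.

*Identifying $\mathbf H^\circ$.* Its Lie algebra contains a nonzero element $a-\gamma a\gamma^{-1}$, which has rank at most four on $V$. Passing to a closed orbit in the projectivized Lie algebra, a long root element of some simple factor has rank at most four. Thus $V_{\mathbb C}=V'\otimes V''$, where $V'$ is an irreducible representation of this factor and $\dim V''\le4$.

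As $\dim V'>4$, the group $\mathbf H$ normalizes this factor and preserves the tensor decomposition. A generator that is not scalar on $V''$ has drop at least $\dim V'$. Hence $\dim V''=1$ and $\mathbf H^\circ$ is simple.

The Hodge cocharacter normalizes $\mathbf H^\circ$ [An] and has two weights on $V$, so $V$ is minuscule [De, §1.3]. Apart from the standard representation of $Sp$, the symplectic minuscule representations are among $\bigwedge^j\mathbb C^{2j}$ with $j\ge3$, the (half-)spin representations, and the $56$-dimensional representation of $E_7$. On these a long root element has rank $\binom{2j-2}{j-1}$, $\frac14\dim V$ and $12$ respectively. All three exceed four. ∎

## 3. The monodromy of moving lines

We use Brylinski's theorem on the Radon transform [Br]. Pulling back to the incidence variety and pushing forward gives an equivalence between perverse sheaves modulo constants on a projective space and on its dual. Its inverse is the dual transform. In particular, the transform of a simple nonconstant pure Hodge module is the sum of one simple nonconstant module and shifted constant sheaves.

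Let $\mathbb G$ be the Grassmannian of lines in $B$. For $\ell=\mathbb P(U)$ put $N=\mathbb C^{n+1}/U$, so that $\mathcal T_\ell\mathbb G=\operatorname{Hom}(U,N)$. On an open subset of $\mathbb G$, define a local system $\mathbb L$ by the orthogonal decomposition
$$IH^1(\ell,V)=IH^1(B,V)\oplus\mathbb L_\ell .$$
By (2.1), $\mathbb L$ has type $(1,1)$. Its polarization is definite, so its monodromy group $G$ is finite. By (II),
$$r:=\operatorname{rk}\mathbb L\le8n-11. \tag{3.1}$$

**Lemma 3.1.** *The representation $\mathbb L$ of $G$ is nonzero, nontrivial and absolutely irreducible.*

*Proof.* Let $P\subset B$ be a general plane. Then $V|_P$ has the same monodromy group as $V$, and $IH^1(P,V)=IH^1(B,V)$. So $\mathbb L|_{P^\vee}$ is the generic fibre of the simple nonconstant summand of the Radon transform of $IC(V|_P)$. It suffices to show that this summand has full support.

Otherwise it is supported on a curve. By inversion, $V|_P$ is then, up to a constant summand, the direct image of an irreducible local system under a cover whose degree is that of the curve. By Lemma 2.4 the degree is one. Then $V|_P$ is constant along the lines of a pencil, again contradicting Lemma 2.4. ∎

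Fix a Whitney stratification adapted to $M$. A branch divisor $\mathcal D\subset\mathbb G$ of $\mathbb L$ consists either of the lines tangent to a nonlinear stratum $\Sigma$ of codimension one, or of the lines meeting a stratum $\Sigma$ of codimension two.

For general $\ell\in\mathcal D$, let $x_0\in\ell\cap\Sigma$ be the point in question. Let $\xi$ be the hyperplane spanned by $\ell$ and the tangent space of $\Sigma$ at $x_0$, and let $N_\xi\subset N$ be the corresponding hyperplane. Then
$$\mathcal T_\ell\mathcal D=\{a\in\operatorname{Hom}(U,N):a(x_0)\in N_\xi\}. \tag{3.2}$$
This space determines $(x_0,\xi)$. Hence $\ell$ is transverse to the stratification at all other points, and $\mathcal D$ is birationally fibred by the spaces
$$\Pi=\{\ell':x_0\in\ell'\subset\xi\}\cong\mathbb P^{n-2}.$$

Let $Y\to\mathbb G$ be the finite normal $G$-cover trivializing $\mathbb L$. Let $\mathcal R\subset Y$ be a prime divisor over $\mathcal D$, with inertia generator $g$. Let $\widetilde\Pi\subset\mathcal R$ be a component of the preimage of a general $\Pi$.

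**Lemma 3.2.**

1. *The stabilizer of $\widetilde\Pi$ in $G$ is generated by $g$ and by elements acting as $\pm1$ on $\operatorname{im}(g-1)$.*
2. *If $\mathcal D$ is the divisor of tangent lines to a nonlinear component of $\Delta$, then $g$ is a reflection or a plane rotation of order at least three.*

*Proof.* Choose affine coordinates and a vector $w$ transverse to $\xi$. For general $\ell\in\Pi$, the lines $\ell+\tau w$ form an arc transverse to $\mathcal D$.

Consider the direct image on $\mathbb G$ of the pullback of $M$ to the universal line. By the proof of Lemma 3.1, it has no summand supported on a divisor. So its vanishing cycles along the arc are $\operatorname{im}(g-1)$. By proper base change, they are also the Morse group at $x_0$, for the function $\tau$, of the restriction of $M$ to the plane swept out by the arc.

By stratified Morse theory [GM], this group is the tensor product of the normal Morse group and the orientation line of the tangential Morse datum. The normal Morse group is constant as $\ell$ varies in $\Pi$. Indeed, in codimension one it is computed on the fixed arc $x_0+\tau w$. In codimension two the planes are normal slices, parametrized by an affine space. Loops in $\Pi$, translated by a small fixed $\tau w$, therefore act by signs. This proves (1).

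In case (2), the equation of $\Delta$ on the plane is $\tau-u^2$ in suitable coordinates. By the Thom–Sebastiani formula, $g$ acts on $\operatorname{im}(g-1)$ as $-\gamma$ acts on $\operatorname{im}(\gamma-1)$. Now apply Lemma 2.2. ∎

Part (1) holds however large the drop of $g$ is. This allows us to avoid classifying the singular fibres of $f$ in codimension two.

## 4. Subvarieties of the fibres

Let $P_x\cong\mathbb P^{n-1}$ be the space of lines through $x$.

**Lemma 4.1.** *Let $Y'$ be an irreducible variety, generically finite and dominant over the Grassmannian of lines in $\mathbb P^m$, $m\ge2$. For general $x$, exactly one component of the preimage of $P_x$ dominates $P_x$.*

*Proof.* Let $B'\to\mathbb P^m$ be the Stein factorization of the map from the universal line over a smooth projective model of $Y'$. A general line lifts to $B'$. Its preimage in $B'$ is irreducible by Bertini's theorem. So $B'\to\mathbb P^m$ has degree one. ∎

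For very general $\ell$, the Mordell–Weil group of $\mathcal A|_\ell$ is finitely generated. After tensoring with $\mathbb Q$, it is the space of Hodge classes in $IH^1(\ell,V)$ [Zu]. Multiplying by an integer to kill torsion, we obtain a $G$-stable lattice $\Lambda\subset\mathbb L$ and rational maps over $B$
$$u_s:\widetilde Y=\{(y,x)\in Y\times B:x\in\ell_y\}\dashrightarrow\mathcal A\qquad(s\in\Lambda).$$
They are additive in $s$, equivariant under $G$, and nonzero for $s\ne0$.

Fix a very general $x\in B$. Let $Y_x\to P_x$ be the induced normal $G$-cover, which is irreducible by Lemma 4.1. Restricting $u_s$ gives $p_s:Y_x\dashrightarrow A_x$.

**Lemma 4.2.** *Each $p_s$ is a morphism, and it is nonconstant if $s\ne0$. Moreover $r\ge n-1$.*

*Proof.* Choose a resolution $Y'\to Y_x$. By Weil's extension theorem, $u_s$ is regular on the universal line over $Y'$ away from the preimage of $\Delta$.

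Suppose a curve $C\subset Y'$ lies over a single line $\ell_0$ and is not contracted by $p_s$. Then $u_s$ induces a homomorphism from the constant Jacobian of the normalization of $C$ to $\mathcal A|_{\ell_0\setminus\Delta}$. It is surjective because $A_x$ is simple. So the period map is constant on $\ell_0$, although it is immersive at $x$. This contradiction shows that $p_s$ descends to a morphism on $Y_x$.

If $p_s$ is constant, then $p_{gs}=p_s$ for all $g\in G$. Hence $s$ is invariant, and $s=0$.

Choose $0\ne v\in H^{1,0}(A_x)$ and an orthonormal basis $s_1,\dots,s_r$ of $\Lambda_{\mathbb R}$. Define $\psi_j=p_{s_j}^*v\in H^1(Y_x,\mathbb C)$ by linearity. The class $\omega=i\sum\psi_j\cup\bar\psi_j$ is $G$-invariant, so it is a multiple of the hyperplane class of $P_x$. It is nonzero, since a nonzero semipositive form represents it on $Y'$. Thus $\omega^{n-1}\ne0$, whereas $\omega^{r+1}=0$. ∎

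A multisection of $f$ gives a map $X\dashrightarrow\mathcal A$ that is an isogeny on the fibres, up to translation. The trace of $\sigma$ is a holomorphic two-form $\sigma_{\mathcal A}$. It vanishes on the fibres and, after rescaling, induces $\theta$. Since $\widetilde Y\to Y$ is a $\mathbb P^1$-bundle, $u_s^*\sigma_{\mathcal A}$ is the pullback of a holomorphic two-form $\sigma_s$ on $Y$.

This form vanishes on $Y_x$ for general $x$. In the decomposition
$${\textstyle\bigwedge^2}(U\otimes N^*)=({\textstyle\bigwedge^2}U\otimes\operatorname{Sym}^2N^*)\oplus(\operatorname{Sym}^2U\otimes{\textstyle\bigwedge^2}N^*)$$
its second component therefore vanishes. So, at a general point of $Y$ and for a basis $x,x'$ of $U$, there is a *symmetric* bilinear form $\varphi_s$ on $N$ with
$$\sigma_s(a,b)=\varphi_s(a(x),b(x'))-\varphi_s(a(x'),b(x)). \tag{4.1}$$
Identify the tangent space of $Y_x$ with $N$. Evaluating $u_s^*\sigma_{\mathcal A}$ on a lift of $w\in\mathcal T_xB$ and on $v\in N$ gives
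$$\langle\theta(w),dp_s(v)\rangle=\varphi_s(\bar w,v), \tag{4.2}$$
where $\bar w$ is the class of $w$ in $N$. In particular, $\varphi_s$ and $\sigma_s$ are additive in $s$.

Write $G_s$ for the stabilizer of $s$, and use $\theta$ to identify $P_x$ with $\mathbb P(H^{1,0}(A_x))$.

**Lemma 4.3.** *For $s\ne0$, the variety $Y_x/G_s$ maps birationally onto the conormal variety of $p_s(Y_x)$ in $A_x\times P_x$. Hence a general fibre of $p_s$ on $Y_x/G_s$ maps birationally onto a linear subspace of $P_x$.*

*Proof.* By (4.2), the one-form corresponding to $\ell$ annihilates $dp_s$ at the points over $\ell$. So $p_s(Y_x)\neq A_x$, and the image lies in the conormal variety. Both are irreducible of dimension $n-1$. The map separates the sheets of $Y_x/G_s\to P_x$, because $p_{gs}\ne p_s$ whenever $gs\ne s$. ∎

## 5. One of these subvarieties is a curve

**Lemma 5.1.** *There is a $G$-orbit $\mathcal E$ of $k\ge2$ nonzero rational subspaces $E\subset\mathbb L$ such that the sum of any four or fewer distinct members is direct, and one of the following holds:*

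*(i) $\dim E=1$ and $k\le r+8$;*

*(ii) $2\le\dim E\le n-4$ and $k\le r/2$.*

*Proof.* By Lemmas 2.3 and 3.2, $G$ contains an element $g$ that is a reflection or a rotation of order at least three. The spaces $\operatorname{im}(g'-1)$, for $g'$ conjugate to $g$, span $\mathbb L$. Group them by the equivalence relation generated by non-orthogonality. This gives a rational orthogonal decomposition $\mathbb L=\bigoplus\mathbb L_b$ into blocks of a common dimension $\rho$, permuted transitively by $G$.

Let $G_b$ be generated by the conjugates belonging to $\mathbb L_b$. A real $G_b$-invariant subspace either contains or is orthogonal to each $\operatorname{im}(g'-1)$. So $G_b$ acts irreducibly on $\mathbb L_{b,\mathbb R}$.

If $\rho\le n-4$, take $\mathcal E=\{\mathbb L_b\}$. It has at least two members by Lemma 4.2.

Suppose $\rho\ge n-3\ge22$. By (3.1) there are at most eight blocks. We use the classifications of Coxeter, Shephard–Todd and Lange–Mikhaîlova [LM, Thm. 1]. In these dimensions, an irreducible finite real group generated by reflections, or generated by plane rotations, is one of the following:

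* a Weyl group of type $A$, $B$ or $D$, or its orientation-preserving subgroup;
* a group that transitively permutes the summands of a decomposition into planes.

The second case cannot occur for $G_b$. An element of drop at most two that moves one of the planes is an involution of drop two, and our generators are not of this kind.

In type $A$, take the $\rho+1$ lines fixed by the subgroups $\mathfrak A_\rho$ of $[G_b,G_b]=\mathfrak A_{\rho+1}$. In types $B$ and $D$, take the $\rho$ eigenlines of the largest normal $2$-subgroup of $G_b$. These lines are rational, any four are independent, and the normalizer of $G_b$ permutes them transitively. The lines from all blocks form the required orbit. ∎

Fix $E\in\mathcal E$, with setwise stabilizer $G_E$. Choose $s\in E\cap\Lambda$ such that $G_s$ fixes $E$ pointwise, and put
$$m=\dim p_s(Y_x),\qquad 1\le m\le n-1 .$$
The maps $p_{s'}$ with $s'\in E\cap\Lambda$ together define a $G_E$-equivariant morphism
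$$p_E:Y_x/G_s\to\operatorname{Hom}(E\cap\Lambda,A_x).$$
By Lemma 4.3 the general fibres of $p_s$ are rational, so $p_E$ is constant on them. Thus $p_E$ and $p_s$ have the same general fibres.

The following estimate is the key step.

**Lemma 5.2.** *Let $R\subset Y_x$ be a prime divisor whose inertia generator $g$ satisfies $gE\ne E$. Then*
$$\dim p_s(R)\le2,\qquad\dim p_E(R)\le\dim E+1 .$$

*Proof.* Since $x$ is general, $R$ is cut out by a divisor $\mathcal R\subset Y$ over some $\mathcal D$, and we may work at a general point of $\mathcal R$. Let $s'$ range over $E\cap\Lambda$.

The preimages of the translates $\mathcal D+\tau w$ foliate a neighbourhood of this point. By (3.2) and (4.1), the restriction of $\sigma_{s'}$ to a leaf is given by $\varphi_{s'}|_{N\times N_\xi}$. Since $\sigma_{s'}$ is holomorphic, this pairing has a limit along $\mathcal R$,
$$\varphi^0_{s'}:N\times N_\xi\to\mathbb C .$$
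By (4.2), the limit also computes $dp_{s'}$ on the tangent space $N_\xi$ of $R$.

The fibre $\widetilde\Pi$ is isotropic for $\sigma_{s'}$. Contract $\sigma_{s'}|_{\mathcal R}$ with the tangent vectors to the space of pairs $(x_0,\xi)$. This gives holomorphic one-forms on $\widetilde\Pi$. At our point they are the functionals $\varphi^0_{s'}(v,\cdot)$ on $N_\xi$, for $v\in N_\xi$.

Let $h$ be one of the generators in Lemma 3.2(1), acting by $\varepsilon=\pm1$ on $\operatorname{im}(g-1)$. Then
$$hs'-hgs'=\varepsilon(s'-gs')\qquad\text{for all }s' .$$
Independence of the members of $\mathcal E$ forces $\{hE,hgE\}=\{E,gE\}$. It follows that either $hs'=\varepsilon s'$ for all $s'$, or $hs'=-\varepsilon gs'$ for all $s'$. Also $\sigma_{gs'}=\sigma_{s'}$ on $\mathcal R$, because $g$ fixes $\mathcal R$ pointwise. Thus $h$ multiplies all our one-forms by the same sign.

The wedge product of any two of them therefore descends to a holomorphic two-form on $\Pi=\mathbb P^{n-2}$, and so vanishes. Hence the one-forms are pointwise proportional. This gives a subspace $K\subset N_\xi$ of codimension at most one with $\varphi^0_{s'}(N_\xi,K)=0$ for all $s'$. Since $N_\xi$ is a hyperplane in $N$, each $dp_{s'}$ has rank at most one on $K$. Both inequalities follow. ∎

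**Proposition 5.3.** *We have $m=1$.*

*Proof.* Put $Q=Y_x/G_E$. It is a finite normal cover of $P_x$ of degree $k\ge2$, and $p_E$ induces a morphism
$$\bar p:Q\to\operatorname{Hom}(E\cap\Lambda,A_x)/G_E$$
with image of dimension $m$. The ramification divisor $R_Q$ of $Q\to P_x$ is supported on the images of the divisors in Lemma 5.2.

*Suppose $3\le m<n-1$.* By Lemma 5.2, a general fibre of $\bar p$ misses $R_Q$. By purity of the branch locus, $Q\to P_x$ is étale along this fibre. The fibre is then smooth, complete and of positive dimension. Its normal bundle is trivial of positive rank, and is a quotient of the pullback of the ample bundle $\mathcal T_{P_x}$. This is impossible.

*Suppose $m=n-1$.* Then $\bar p$ is generically finite, and it maps $R_Q$ to a set of dimension at most $n-3$. A rational function with poles only on $R_Q$ is thus regular in codimension one on the Stein factorization of $\bar p$. Hence $h^0(Q,R_Q)=1$.

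Let $\pi:Q'\to P_x$ be the map from a resolution of $Q$. By Kollár vanishing [Ko], $\pi_*\omega_{Q'}\otimes\mathcal O(n)$ is $0$-regular, hence globally generated, and it has rank $k$. Its sections give sections of $K_Q+n\mathcal O(1)\sim R_Q$. So $h^0(Q,R_Q)\ge2$, a contradiction.

*Suppose $m=2$.* Put $\Gamma=G_E/G_s$. Let $F$ be a $\Gamma$-equivariant resolution of the image of $p_E$ on which the Gauss map of $p_s(Y_x)\subset A_x$ is a morphism. The one-forms on $A_x$ generate a locally free subsheaf $\mathcal K\subset\Omega_F^1$ of rank two. The number $c_2(\mathcal K)$ is the degree of the conormal variety over $P_x$, so Lemma 4.3 gives $c_2(\mathcal K)=k|\Gamma|$.

Miyaoka's inequality $c_1^2\le3c_2$ holds for locally free rank two subsheaves of $\Omega^1_F$ with globally generated determinant [Mi]; see also [La]. Therefore
$$c_1(\mathcal K)^2\le3k|\Gamma|. \tag{5.1}$$

The primitive part of $H^2(A_x)$ is an irreducible Hodge structure by Lemma 2.4. So $H^{2,0}(A_x)$ injects into $H^0(\det\mathcal K)$. The Gauss map is generically finite because $A_x$ is simple [GH, §4]. Its Plücker image is thus a nondegenerate surface in $\mathbb P^{c+1}$, where $c=\binom n2-2$. Such a surface has degree at least $c$, and at least $2c$ if it is not birationally ruled [Be, §1].

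By Lemma 4.3, $\Gamma$ acts faithfully on $F$ and preserves the Gauss map. So $c_1(\mathcal K)^2\ge c|\Gamma|$. In case (ii) of Lemma 5.1, (5.1) now gives $c\le3r/2$.

In case (i) we have $\Gamma\subset\{\pm1\}$. The two-forms descend to $F/\Gamma$, which is therefore not ruled. The Gauss map on $F/\Gamma$ either is birational or has degree at least two. Either way $c_1(\mathcal K)^2\ge2c|\Gamma|$, and (5.1) gives $c\le3(r+8)/2$.

In both cases (3.1) yields $n^2-n-4\le3(8n-3)$. This is false for $n\ge25$. ∎

## 6. The surface

By Proposition 5.3 and (4.2), $\varphi_s$ has rank one. Its kernel defines a hyperplane containing $\ell$, and hence a map $h:Y/G_s\dashrightarrow B^\vee$. By Lemma 4.3, a general fibre of $p_s$ maps birationally onto the space of lines through $x$ in this hyperplane, and $h$ is constant on it.

Letting $x$ vary on $\ell$, we see that $dh$ vanishes on $\operatorname{Hom}(U,\ker\varphi_s)$, which has dimension $2n-4$. On the other hand, a general fibre of $h$ is generically finite over the $(2n-4)$-dimensional Grassmannian of lines in a hyperplane. So the image of $h$ is a surface $Z\subset B^\vee$. By Lemma 4.1, each component of a general fibre is birational to this Grassmannian.

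Let $h_0:S_0\to Z$ be a smooth projective model of the Stein factorization of $h$. Then $Y/G_s$ is birational to $\{(z,\ell):\ell\subset h_0(z)\}$, and $u_s$ factors through $\{(z,x):x\in h_0(z)\}$. So the hyperplane section of $S_0$ defined by $x$ maps nontrivially to the simple variety $A_x$. Consequently $V$ is a summand of the first cohomology of these hyperplane sections. By Lemma 2.4, $Z$ spans $B^\vee$, and so $\deg Z\ge n-1$.

By Radon inversion, the nonconstant summand of the transform of $M$ is a simple summand of $Rh_{0*}\mathbb Q[2]$. It is not supported at a point. It is therefore $IC_Z(\mathcal L)$, for an absolutely irreducible rational local system $\mathcal L$ with finite monodromy.

Let $\psi:S\to Z$ be a smooth projective equivariant model of the Galois cover trivializing $\mathcal L$. Put $K=K_S$ and $L=\psi^*\mathcal O(1)$. Let $\mathbb V\subset H^0(S,L)$ be the $(n+1)$-dimensional space of linear forms. Choose an idempotent $e$ of the rational group algebra that cuts out one copy of $\mathcal L$.

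**Lemma 6.1.** *We have $T\subset eH^2(S)$. The space $eH^0(K)$ is spanned by one form $\sigma_S$, and*
$$eH^0(K+L)=\sigma_S\cdot\mathbb V. \tag{6.1}$$
*If $\mathcal L$ is nontrivial, then $\dim eH^1(S)=\dim IH^2(B,V)$.*

*Proof.* Let $I\subset S\times B$ be the universal hyperplane section, with projection $\pi:I\to B$. The complex $eR\pi_*\mathbb Q$ is a sum of shifts of $IC(V)$, of constant sheaves, and of constant sheaves on hyperplanes. The last come from curves contracted by $\psi$, and they contribute only to even cohomology. Since $I$ is a projective bundle over $S$, the inclusion $T\subset IH^1(B,V)$ gives $T\subset eH^2(S)$.

Put $q=\dim eH^{1,0}(S)$. By [Ko, Sa2], $e\pi_*\omega_{I/B}=\mathcal T_B\oplus\mathcal O^q$. Adjunction gives an exact sequence
$$0\to eH^0(K)\otimes\mathcal O\to eH^0(K+L)\otimes\mathcal O(1)\to\mathcal T_B\oplus\mathcal O^q\to eH^1(K)\otimes\mathcal O .$$
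Neither $\mathcal O(1)$ nor $\mathcal T_B$ has a nonzero map to $\mathcal O$, so the image of the middle map is $\mathcal T_B$. Twisting by $\mathcal O(-1)$ gives $\dim eH^0(K+L)=n+1$. Comparing ranks gives $\dim eH^0(K)=1$. This proves (6.1).

If $\mathcal L$ is nontrivial, the constant summand is $eH^1(S)[-1]$. Computing $eH^3(I)$ by the two projections gives
$$eH^3(S)\oplus eH^1(S)\cong IH^2(B,V)\oplus eH^1(S).$$
The last assertion follows by hard Lefschetz. ∎

**Lemma 6.2.** *The local system $\mathcal L$ is nontrivial of rank one.*

*Proof.* Suppose first that the dual variety of $Z$ is not a hypersurface. Then $Z$ is a cone or a tangent developable [GH]. After blowing up $S$, let $\pi:S\to C$ be the map to the curve parametrizing the rulings. An osculating hyperplane contains a general ruling with multiplicity at least $n-1$. So $L-(n-1)\pi^*(c)$ is effective for general $c\in C$.

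Choose a simple summand $W$ of the variation $eR^1\pi_*\mathbb Q$ with $T\subset IH^1(C,W)$, and let $2d$ be its rank. The corresponding summand $\mathcal H$ of $e\pi_*\omega_S$ has rank $d$, and $h^0(\mathcal H)=1$ by Lemma 6.1. The variation $W$ is nonconstant, since otherwise $IH^1(C,W)$ would have dimension four. Thus $IH^2(C,W)=0$, and so $h^1(\mathcal H)=0$. Riemann–Roch and (6.1) give
$$1+d(n-1)\le h^0\bigl(\mathcal H((n-1)c)\bigr)\le n+1 .$$
Hence $d=1$, contradicting Lemma 2.1.

So the dual of $Z$ is a hypersurface. A general tangent hyperplane section has a node at a general point of $Z$. By the Picard–Lefschetz formula, the monodromy of $V$ around the dual hypersurface is unipotent of drop $\operatorname{rk}\mathcal L$. Lemma 2.2 gives $\operatorname{rk}\mathcal L=1$. If $\mathcal L$ were trivial, Lemma 6.1 would give $p_g(S)=1$, contradicting Lemma 2.1. ∎

## 7. The double cover

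Now $\psi:S\to Z$ has degree two, with involution $\iota$, and $e$ projects onto the anti-invariant part. We denote this part by a superscript minus. Note that $L$ is nef and $L^2\ge2(n-1)\ge48$.

The surface $S$ has $p_g>0$. If its Kodaira dimension is zero, then $p_g=1$, contradicting Lemma 2.1(1). If its Kodaira dimension is one, let $S\to C$ be the elliptic fibration. The anti-invariant part of $R^1$ for $S\to C/\iota$ has rank at most two, and its $IH^1$ contains $T$ and has $h^{2,0}=1$. This contradicts Lemma 2.1(2).

Thus $S$ is of general type, and $\Theta=\operatorname{div}(\sigma_S)$ satisfies $L\cdot\Theta>0$. By (6.1), every anti-invariant section of $K+L$ vanishes on $\Theta$. We show that this is impossible. Put $q=h^{1,0}(S)^-$.

### The case $q=0$

Let $\widetilde C\subset S$ be a general hyperplane section. The double cover $\widetilde C\to C=\widetilde C/\iota$ is defined by a nontrivial line bundle $\eta$ of nonnegative degree. Since $H^1(K)^-=0$, (6.1) gives
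$$H^0(C,K_C+\eta)=\sigma_S\cdot\mathbb V|_C .$$
So $|K_C+\eta|$ has a base point $p$, and its moving part defines a birational map.

Riemann–Roch gives $h^0(p-\eta)=1$, which leaves two possibilities.

* If $\eta\sim p$, then $2p$ is linearly equivalent to the reduced branch divisor, and the moving part is $|K_C|$.
* If $\eta\sim p-p'$ with $p'\ne p$, then $2p\sim2p'$, and the moving part is $|K_C-2p'|$.

In both cases $C$ is hyperelliptic and the moving part is composed with the $g^1_2$. This contradicts birationality.

### The case $q>0$

**Step 1: $q\ge2^9$.** By Lemma 6.1 and the decomposition theorem, $H^3(X)$ contains the Hodge substructure $IH^2(B,V)$, of dimension $2q$. The Lie algebra of the Hodge group of $H^*(X)$ is the subalgebra $\mathfrak{so}(T)$ of the LLV algebra [GKLR, Prop. 2.38]. Its weights on $H^3(X)$ are half-integral, because the two Hodge degrees there differ by an odd number. The Weyl orbit of such a weight has at least $2^{10}$ elements, as $\dim T\ge22$.

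**Step 2: a divisor with trivial normal bundle.** We use Reider's method [Re]. Let $p$ be a general point of a component of $\Theta$ not contracted by $\psi$.

If $p$ is a base point of $|K+L|$, put $\zeta=\{p\}$. This is the case if $\iota p=p$, since invariant sections of $K+L$ vanish on fixed curves. Otherwise put $\zeta=\{p,\iota p\}$; then every section of $K+L$ vanishing at one of these points vanishes at the other. In both cases there is a locally free extension
$$0\to\mathcal O\to\mathcal V\to\mathcal I_\zeta(L)\to0 .$$
Bogomolov's instability theorem gives a sequence
$$0\to\mathcal O(L-D_1)\to\mathcal V\to\mathcal I_{\zeta'}(D_1)\to0,$$
where $D_1$ is an effective divisor containing $\zeta$, and
$$2L\cdot D_1<L^2,\qquad(L-D_1)\cdot D_1+\operatorname{length}\zeta'=|\zeta| .$$
A general hyperplane section through $\psi(p)$ contains $\zeta$ and no component of $D_1$. So $L\cdot D_1\ge|\zeta|$.

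The Hodge index theorem gives $D_1^2<\frac12L\cdot D_1$. Hence $L\cdot D_1\le3$, and then $D_1^2\le9/L^2<1$. It follows that
$$L\cdot D_1=|\zeta|\le2,\qquad D_1^2=0,\qquad\zeta'=\emptyset .$$
On $D_1$, the given section of $\mathcal V$ is a section of $\mathcal O_{D_1}(L-D_1)$ with zero scheme $\zeta$. The hyperplane section also cuts out $\zeta$ on $D_1$. Therefore
$$\mathcal O_{D_1}(D_1)\cong\mathcal O_{D_1}. \tag{7.1}$$

Put $D=D_1+\iota D_1$. It is nef with $L\cdot D\le4$, so $D^2=0$ by the Hodge index theorem. By Zariski's lemma, $D=\sum F_i$, with repetitions allowed, where each $F_i$ is the primitive divisor of square zero on a connected component of $\operatorname{Supp}D$. Each $F_i$ is nef and numerically connected, and $L\cdot F_i\ge1$. So there are at most four terms.

A numerically trivial line bundle on $F_i$ has at most one section [BHPV, II.12]. Thus $h^0(\mathcal O_D)\le4$, and
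$$h^0(\mathcal O_D(L))\le8. \tag{7.2}$$

**Step 3: $H^1(K+L-D)=0$.** Otherwise there is a nonsplit extension of $\mathcal O(L-D)$ by $\mathcal O$. Bogomolov's theorem gives a nonzero effective divisor $J$ with
$$(L-D-J)\cdot J\le0,\qquad(L-D-2J)\cdot L>0 .$$
Put $D'=D+2J$. Then $D'^2\ge4L\cdot J\ge0$, and the Hodge index theorem gives
$$D'^2<L\cdot D'\le4+\tfrac12D'^2 .$$
So $L\cdot D'\le7$, and $(D+D')^2\le11^2/48<4$. But $(D+D')^2=D'^2+4D\cdot J$ is divisible by four, and both terms are nonnegative. Hence $D'^2=D\cdot J=0$. This forces $L\cdot J=J^2=0$, contradicting the Hodge index theorem.

**Step 4: $K\cdot D\le32$.** Let $\Phi$ be the fixed curve of $\iota$, possibly empty. The divisor $D$ has invariant local equations, and $\iota$ acts by $-1$ on $K+L$ along $\Phi$. Riemann–Roch and the holomorphic Lefschetz formula give
$$\chi(K+L)^--\chi(K+L-D)^-=\tfrac14(K+2L+\Phi)\cdot D\ \ge\ \tfrac14K\cdot D .$$
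The first term is $n+1$, by (6.1) and Kawamata–Viehweg vanishing. By Step 3, (6.1) and (7.2),
$$\chi(K+L-D)^-\ge h^0(K+L-D)^-\ge n+1-8 .$$
This proves the claim.

**Step 5: the contradiction.** Let $F$ be one of the $F_i$ supported in $D_1$. Since $K$ is effective and all the $F_i$ are nef, $K\cdot F\le32$. So $h^1(\mathcal O_F)\le17<q$.

The anti-invariant Albanese variety of $S$ therefore has a nonzero quotient in which $F$ is contracted to a point. Since $F^2=0$, the image of $S$ in this quotient is a curve. Stein factorization gives a fibration $S\to C$ having a multiple $\mu F$ as a fibre. The involution acts nontrivially on $C$, because $C$ carries nonzero anti-invariant one-forms.

The bundle $\mathcal O_F(F)$ has order $\mu$ [BHPV, III.8]. By (7.1) we get $\mu F\le D_1$, so a general fibre has $L$-degree at most two. This fibre is not rational, so it cannot map birationally onto a line or a conic. It must be a double cover of a line. As $\psi$ has degree two, the general fibre is then $\iota$-invariant, and $\iota$ acts trivially on $C$.

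This contradiction proves the Theorem. ∎
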